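\documentclass[10pt,reqno]{amsart}
\usepackage[top=.9in, left=.9in, right=.9in, bottom=.8in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\II}{\mathrm{II}}
\newcommand{\pihalf}{\tfrac{\pi}{2}}

\title[Disconnected and annular stable solutions for convex bodies]{Disconnected and annular stable solutions of the relative isoperimetric problem for convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We establish three results on stability in the presence of a convex wall. (1) In every sufficiently high dimension there is a smooth strictly convex body outside of which a disconnected set is a strict local minimizer of the relative isoperimetric problem, with quadratic growth of the perimeter. The connectivity theorem of Sternberg and Zumbrun thus has no exterior counterpart. (2) Outside the same body, a bistable reaction--diffusion equation with Neumann conditions has a stable positive solution that decays at infinity, so the Casten--Holland--Matano theorem has no exterior counterpart either. (3) Inside a strictly convex body in $\R^3$, a stable free boundary surface of constant mean curvature can be an annulus, but it must be a disc if its boundary is connected.
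\end{abstract}
\maketitle

\section{Introduction}

The analysis of a geometric variational problem usually begins with its stable critical points. They include the minimizers, they are the states at which one expects the gradient flow to settle, and a quantitative theory is built by expanding the energy around them. Convexity is the standard hypothesis under which they are expected to be simple.

This paper concerns the relative isoperimetric problem for a convex body $\Om\subset\R^n$ with smooth boundary $\Si$, that is, the problem of minimizing the relative perimeter $P(E;U)$ among sets $E\subset U$ of given volume. Here $U=\R^n\setminus\Om$ in the \emph{exterior} problem and $U=\Om^\circ$ in the \emph{interior} problem. We write $N$ for the outer unit normal of $\Om$ and $\II(v,v)=v\cdot\nabla_vN\ge0$ for the second fundamental form of $\Si$, and call $\Om$ \emph{strictly convex} if $\II>0$.

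A bounded open set $E\subset U$ is \emph{critical} if its interface $M=\overline{\partial E\cap U}$ is a smooth compact hypersurface of constant mean curvature $H$ that meets $\Si$ orthogonally along $\partial M$. We compute $H$ and the second fundamental form $A$ of $M$ with respect to the outer normal $\nu$ of $E$, so that the unit ball has $H=n-1$. The second variation is (see \cite{RV,SZ})
\begin{equation}\label{eq:Q}
Q(\vp)=q(\vp)\pm\int_{\partial M}\II(\nu,\nu)\,\vp^2,\qquad q(\vp):=\int_M|\nabla\vp|^2-|A|^2\vp^2,
\end{equation}
with the plus sign in the exterior problem and the minus sign in the interior problem. We call $E$, or $M$, \emph{stable} if $Q(\vp)\geq0$ for all $\vp\in H^1(M)$ with mean zero, and \emph{strictly stable} if the inequality is strict for all such $\vp\ne0$. We call it \emph{strongly stable} if $Q(\vp)>0$ for all $\vp\neq 0$, with no condition on the mean.

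Inside a strictly convex body, constants make $Q$ negative on each component of $M$, so a stable interface is connected. This is the principle behind the connectivity theorem of Sternberg and Zumbrun \cite{SZ} for local minimizers, which holds in all dimensions. Outside a convex body the boundary term has the opposite sign, but in the plane the conclusion survives. Indeed, a circular arc that meets $\Si$ orthogonally from the outside contains a half circle, and a half circle carries a Jacobi field vanishing at its ends.

Starting from the fact that a planar minimizer is bounded by a single arc, M\"ader-Baumdicker, Neumayer, Park and Rupflin \cite{MNPR} recently obtained \L ojasiewicz inequalities, exponential convergence of the gradient flow, and quadratic stability for the exterior problem in $\R^2$. They note that already the connectedness of minimizers is unknown in higher dimensions.

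There are good reasons to expect the planar picture to persist. Stable hypersurfaces outside a ball are spherical caps, by Wang and Xia \cite{WX}. For general $\Om$, the proof of the relative isoperimetric inequality by Choe, Ghomi and Ritor\'e \cite{CGR} shows that the Gauss image of every component covers at least half of the sphere, which is the natural substitute for containing a half circle. Our first main result shows that this expectation is wrong.

\begin{theorem}\label{thm:ext}
There is $n_0$ such that for every $n\ge n_0$ there exist a smooth strictly convex body $\Om\subset\R^n$ and two connected critical sets $E_1,E_2\subset\R^n\setminus\Om$ with the following properties. They have disjoint closures and the same mean curvature $H>0$, each wets an open subset of $\Si$, and
\begin{enumerate}[\rm(i)]
\item $E_1$ is strongly stable, and its interface is diffeomorphic to $\Sp^{n-3}\times\Sp^1\times[0,1]$;
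\item the disconnected set $E=E_1\cup E_2$ is strictly stable, and there are $c,\delta>0$ such that
\begin{equation}\label{eq:quad}
P(F;\R^n\setminus\Om)-P(E;\R^n\setminus\Om)\ \ge\ c\,|F\Delta E|^2
\end{equation}
for every set of finite perimeter $F\subset\R^n\setminus\Om$ with $|F|=|E|$ and $|F\Delta E|\le\delta$.
\end{enumerate}
\end{theorem}

The drop $E_1$ is stable even when its volume is free to change and only the pressure $H$ is fixed. This has a consequence for diffuse interfaces. By Casten and Holland \cite{CH} and Matano \cite{Mat}, stable solutions of $\Delta u+f(u)=0$ with Neumann conditions in a bounded convex domain are constant. Stable patterns are known to arise in domains with necks \cite{Mat,KS}. Outside a convex, or merely star-shaped, obstacle, Berestycki, Hamel and Matano \cite{BHM} proved for bistable $f$ that a solution tending at infinity to the state of lower energy is constant. Our second result is that a convex obstacle can support a stable pattern when the state at infinity is the other one.

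\begin{theorem}\label{thm:pattern}
Let $\Om$ and $H$ be as in Theorem~\ref{thm:ext}. For $\sigma>0$ set $f(u)=u(1-u)(u-a)$ with $a=\frac12-\frac{\sigma H}{\sqrt2}$. If $\sigma$ is small enough, then the problem
\begin{equation}\label{eq:AC}
\sigma^2\Delta u+f(u)=0\ \text{ in }\R^n\setminus\Om,\qquad \partial_Nu=0\ \text{ on }\Si,\qquad u(x)\to0\ \text{ as }|x|\to\infty,
\end{equation}
has a solution $0<u<1$ that is stable, in the sense that $\int_{\R^n\setminus\Om}\sigma^2|\nabla\vp|^2-f'(u)\vp^2\ge0$ for all $\vp\in C_c^\infty(\R^n)$.
\end{theorem}

Our last result concerns the interior problem in $\R^3$. Here the interface is connected and the question is its topology. Ros \cite{Ros05} conjectured that isoperimetric surfaces in a strictly convex body are discs, and the progress on this conjecture has come from stability. Ros and Vergasta \cite{RV} showed that the genus $g$ and the number $r$ of boundary curves of a stable surface satisfy either $g\le1$ and $r\le3$, or $g\in\{2,3\}$ and $r=1$. Ros \cite{Ros08} proved that stable minimal surfaces are discs, and Nunes \cite{Nunes} obtained $g=0$ under a pinching condition on $\II$. See also \cite{CdO}, and \cite{WX} for the ball. We show that the stable form of the conjecture is false, and that a disconnected contact line is the only way in which it can fail.

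\begin{theorem}\label{thm:int}
\begin{enumerate}[\rm(i)]
\item There is a smooth strictly convex body of revolution in $\R^3$ that contains a strictly stable critical set whose interface is an annulus. This set is a strict $L^1$-local minimizer at fixed volume.
\item In any smooth strictly convex body in $\R^3$, a compact, connected, orientable, stable free boundary surface of constant mean curvature with connected boundary is a disc.
\end{enumerate}
\end{theorem}

In particular, Ros's conjecture is equivalent to the connectedness of the contact line of isoperimetric surfaces.

We should be clear about what is not proved. Our examples are local minimizers, and we do not claim that they are global ones. They therefore decide neither the question about minimizers in \cite{MNPR} nor Ros's conjecture. They show that these questions cannot be settled by the first and second variation, or even by local minimality. We have not computed $n_0$, and we do not know whether Theorem~\ref{thm:ext} holds for $n=3$.

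Let us sketch the construction of $E_1$. A large value of $\II(\nu,\nu)$ pins the contact line. It is thus enough to find a hypersurface of constant mean curvature that is stable with Dirichlet conditions and whose conormals support a convex body. We look for one that is invariant under $O(n-2)\times O(2)$, so that it is generated by a planar arc. For the conormals to be supporting, the arc has to turn by at least $\pi$. On an arc turning by exactly $\pi$, with conormal $\mp e$ at the ends, the function $\nu\cdot e$ is almost a Jacobi field. The sign of $q(\nu\cdot e)$ is decided by two small competing terms. One is the squared curvature of the obstacle along the orbits, and it destabilizes. The other comes from the variation of the mean curvature of the obstacle across the wetted strip, and it stabilizes. We show that the second term wins if the drop is wide and flat, which happens when $H$ is only slightly larger than the mean curvature of the obstacle. The set $E_2$ is a pinned spherical cap slightly larger than a half ball.

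Tubes and half-tubes of constant mean curvature around minimal submanifolds have been constructed before, notably in \cite{MP,FM}, but those are highly unstable. For recent results on global minimizers outside convex bodies we refer to \cite{FMMN,FJMP}.

\section{Preliminaries}

\subsection{The second variation}
We write $L=\Delta_M+|A|^2$ for the Jacobi operator. If $H$ is constant, then $L(\nu\cdot e)=0$ for every fixed $e\in\R^n$. A form is called \emph{coercive} on a subspace of $H^1(M)$ if it is bounded below there by $c\|\vp\|^2_{H^1}$ for some $c>0$. By Rellich's theorem, $q$ and $Q$ are coercive on any closed subspace on which they are positive definite. Coercivity on $H^1_0(M)$ or $H^1(M)$, or on their subspaces of mean zero, persists under small smooth deformations of $M$. The first lemma expresses the pinning effect of a strongly curved obstacle.

\begin{lemma}\label{lem:pin}
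Let $M$ be a compact hypersurface with boundary and let $V\subset H^1(M)$ be a closed subspace. If $q$ is positive definite on $V\cap H^1_0(M)$, then $q(\vp)+\Lambda\int_{\partial M}\vp^2$ is coercive on $V$ for all large $\Lambda$.
\end{lemma}
\begin{proof}
Otherwise there are $\vp_k\in V$ with $\|\vp_k\|_{H^1}=1$ and $q(\vp_k)+k\int_{\partial M}\vp_k^2\le1/k$. A subsequence converges weakly in $H^1$ and strongly in $L^2$ to some $\vp\in V$ with zero trace and $q(\vp)\le0$. Hence $\vp=0$. But then $\int|\nabla\vp_k|^2\le 1/k+\int|A|^2\vp_k^2\to0$, contradicting the normalization.
\end{proof}

To pass from stability to local minimality we use the main theorem of Julin and Pisante \cite{JP}, in the case without nonlocal term. It states that if $U$ is a bounded smooth domain and $E\subset U$ is a strictly stable critical set, then there are $c,\delta>0$ with
\begin{equation}\label{eq:JP}
P(F;U)\ge P(E;U)+c|F\Delta E|^2\qquad\text{whenever }F\subset U,\ |F|=|E|,\ |F\Delta E|\le\delta .
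\end{equation}

\begin{lemma}\label{lem:local}
The estimate \eqref{eq:JP} also holds for strictly stable critical sets in $U=\R^n\setminus\Om$.
\end{lemma}
\begin{proof}
Write $P=P(\,\cdot\,;U)$ and fix $\rho$ with $\Om\cup\overline E\subset B_\rho$. Let $|F|=|E|$ and $|F\Delta E|\le\delta$ with $\delta$ small. We may assume $P(F)\le P(E)+1$. Set $\mu(r)=|F\setminus B_r|$ and $b=\frac n2|B_1|^{1/n}$. For a.e.\ $r>\rho$, the isoperimetric inequality for $F\setminus B_r$ gives
\[
P(F\cap B_r)\le P(F)-2b\,\mu(r)^{1-1/n}+2|\mu'(r)|.
\]
Since $\mu(\rho)\le\delta$ is small, there is such an $r\in(\rho,\rho+1)$ with $2|\mu'(r)|\le b\,\mu(r)^{1-1/n}$. Let $\mu=\mu(r)$. We restore the volume of $F\cap B_r$ by flowing for a time at most $2\mu$ along a fixed field $Z\in C_c^\infty(B_\rho\setminus\Om;\R^n)$ with $\int_E\operatorname{div}Z=1$. This yields $F'\subset B_{\rho+1}\setminus \Om$ with $|F'|=|E|$, $|F'\Delta F|\le C\mu$ and
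\[
P(F')\le P(F)-b\mu^{1-1/n}+C\mu\le P(F)-\mu .
\]
Applying \eqref{eq:JP} to $F'$ in $B_{\rho+1}\setminus\Om$ gives $P(F)-P(E)\ge c|F'\Delta E|^2+\mu\ge c'|F\Delta E|^2$.
\end{proof}

\subsection{Convex bodies with prescribed curvature along given orbits}
Fix an even probability density $\chi\in C_c^\infty(-1,1)$ and consider the usual regularized maximum
\[
\max\nolimits_\delta(t_1,\dots,t_k)=\int_{\R^k}\max_i(t_i+\delta s_i)\prod_i\chi(s_i)\,ds .
\]
It is smooth, symmetric and convex, and its partial derivatives are nonnegative with sum $1$. It lies between $\max_i t_i$ and $\max_i t_i+\delta$, and it equals $t_i$ if $t_i\ge t_j+2\delta$ for all $j\ne i$. In particular, a regularized maximum of functions with positive definite Hessian has positive definite Hessian.

\begin{lemma}\label{lem:body}
Let $\Pi\subset\R^2$ be a compact convex polygon and let $K_0\subset\Pi^\circ$ be compact. Choose a point $p_i$ in the relative interior of each side, and let $\Lambda>0$. Then there is $G\in C^\infty(\R^2)$ with $D^2G>0$ such that $G<0$ on $K_0$, the body $K=\{G\le0\}$ is contained in $\Pi$, and $\partial K$ passes through each $p_i$ with curvature $\Lambda$. The function $G$ is invariant under every reflection that preserves $\Pi$ and $\{p_i\}$.
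\end{lemma}
\begin{proof}
Let $\ell_i$ be the affine function with $|\nabla\ell_i|=1$ that vanishes on the $i$th side and is nonpositive on $\Pi$. Choose an even smooth function $h$ with $h(0)=0$, $h''>0$ and $h''(0)=\Lambda$ that is very small on $[0,\operatorname{diam}\Pi]$. This is achieved by taking $h''$ to be a narrow bump plus a small constant. Let $g_i(p)=\ell_i(p)+h(|p-p_i|)$ and $G=\max_\delta(g_1,\dots,g_k)$. Then $D^2G>0$ and $G\ge\max_i\ell_i$. If $h$ and $\delta$ are small, then $G<0$ on $K_0$ and $G=g_i$ near $p_i$. Finally $|\nabla g_i(p_i)|=1$ and $D^2g_i(p_i)=\Lambda\,\mathrm{Id}$.
\end{proof}

Note that $K$ is tangent at $p_i$ to the $i$th side. If $G$ is even in its first variable, then $G(|X|,y)$ is smooth on $\R^k\times\R$. Its Hessian is positive definite, as the additional eigenvalue is $\partial_1G/|X|>0$. The same applies to $G(|X|,|Y|)$ if $G$ is even in both variables. The sets where these functions are nonpositive are thus smooth strictly convex bodies. Along the orbit of $p_i$, their curvature in the direction of the profile curve is $\Lambda$.

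\section{Proof of Theorem~\ref{thm:ext}}

Throughout this section $n=m+3$, and we write points of $\R^n=\R^{m+1}\times\R^2$ as $(X,Y)$, with $x=|X|$ and $y=|Y|$.

\subsection{Invariant hypersurfaces}
Let $p(s)$ be a unit speed arc in the quadrant $\{x>0,\,y>0\}$, with tangent $T$, normal $\nu=(\nu_x,\nu_y)$ and curvature $\kappa$, so that $\nu'=\kappa T$ and $T'=-\kappa\nu$. It generates the hypersurface $\{(X,Y):(|X|,|Y|)\in p\}$, whose principal curvatures are $\kappa$, $\nu_x/x$ with multiplicity $m$, and $\nu_y/y$. In terms of the weight $\omega(x,y)=x^my$ we have
\begin{equation}\label{eq:H}
H=\kappa+\nabla\log\omega\cdot\nu,\qquad |A|^2=\kappa^2-D^2\log\omega(\nu,\nu),
\end{equation}
and on invariant functions $L\vp=\omega^{-1}(\omega\vp')'+|A|^2\vp$.

\begin{lemma}\label{lem:jacobi}
If $H$ is constant and $e=(e_x,e_y)\in\R^2$ is fixed, then
\begin{equation}\label{eq:Lj}
L(\nu\cdot e)=\frac{m\,e_x\nu_x}{x^2}+\frac{e_y\nu_y}{y^2}.
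\end{equation}
\end{lemma}
\begin{proof}
Differentiating the first identity in \eqref{eq:H} gives $\kappa'+\kappa\,\omega'/\omega=-D^2\log\omega(\nu,T)$. Since $(\nu\cdot e)'=\kappa\,T\cdot e$, we get
\[
\omega^{-1}\big(\omega(\nu\cdot e)'\big)'=-D^2\log\omega(\nu,T)\,T\cdot e-\kappa^2\,\nu\cdot e .
\]
Adding $|A|^2\nu\cdot e$ leaves $-D^2\log\omega(\nu,e)$, which is the right-hand side of \eqref{eq:Lj}.
\end{proof}

\subsection{The model arc}
Our arc will be a perturbation of an explicit solution of \eqref{eq:H} for the weight $e^z$ in a plane with coordinates $(z,w)$. Let $H>1$, and use as parameter the angle $\theta$ for which $\nu=(\cos\theta,\sin\theta)$. The equation becomes $\kappa=H-\cos\theta$, and its solution through the origin is
\begin{equation}\label{eq:model}
z_0(\theta)=\log\frac{H-1}{H-\cos\theta},\qquad w_0(\theta)=\int_0^\theta\frac{\cos t}{H-\cos t}\,dt .
\end{equation}
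The two competing terms described in the introduction are the two terms of the integral
\[
J(H):=\int_{-\pi/2}^{\pi/2}\frac{\cos\theta\,\big(2w_0(\theta)\sin\theta-\cos\theta\big)}{(H-\cos\theta)^2}\,d\theta .
\]

\begin{lemma}\label{lem:J}
We have $J(H)\to+\infty$ as $H\downarrow1$.
\end{lemma}
\begin{proof}
Let $b=w_0'=\cos\theta/(H-\cos\theta)$. The function $b-\log(1+b)$ vanishes at $\pm\pihalf$, and its derivative is $-\sin\theta\cos\theta/(H-\cos\theta)^2$. An integration by parts therefore gives
\[
J(H)=\int_{-\pi/2}^{\pi/2}\Big(2b\big(b-\log(1+b)\big)-b^2\Big)d\theta=\int_{-\pi/2}^{\pi/2}\big(b^2-2b\log(1+b)\big)\,d\theta .
\]
The last integrand is at least $\frac12b^2-C$ for an absolute constant $C$, and $\int b^2\to\infty$ by monotone convergence.
\end{proof}

From now on we fix $H>1$ with $J:=J(H)>0$. For the rest of this section, the constants $c,C$ and those implicit in $O(\cdot)$ depend only on $H$.

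\subsection{A stable ring}
For large $m$ we set
\[
\eps=m^{-1/5},\qquad p_*=(m,\eps^{-1}).
\]

\begin{proposition}\label{prop:ring}
For all large $m$ there is an embedded arc in $B_C(p_*)$, with endpoints $p_\pm$, that generates a hypersurface $M_1$ of constant mean curvature $H$ and has the following properties. Here $N_\pm$ denotes the unit tangent at $p_\pm$ pointing into the arc.
\begin{enumerate}[\rm(a)]
\item The form $q$ is positive definite on $H^1_0(M_1)$.
\item Both components of $N_\pm$ are positive, the second being at most $2\eps$, and $(p_\mp-p_\pm)\cdot N_\pm<0$.
\item Every interior point $p$ of the arc satisfies $(p-p_-)\cdot N_->0$ or $(p-p_+)\cdot N_+>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it Step 1: Comparison with the model.}
Let $e_0=(1,\eps)/\sqrt{1+\eps^2}$ and $\tau_0=(-\eps,1)/\sqrt{1+\eps^2}$, and introduce coordinates by $p=p_*+ze_0+w\tau_0$. On bounded sets of $(z,w)$ we have
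\[
\nabla\log\omega=\Big(\frac mx,\frac1y\Big)=e_0+O(\eps^2),
\]
and the derivatives of this vector field are $O(\eps^2)$. Put $\nu(\theta)=\cos\theta\,e_0+\sin\theta\,\tau_0$ and $T(\theta)=\frac{d\nu}{d\theta}$, and solve
\[
\frac{dp}{d\theta}=\frac{T(\theta)}{\kappa},\qquad\kappa:=H-\nabla\log\omega(p)\cdot\nu(\theta),\qquad p(0)=p_* .
\]
By \eqref{eq:H}, this curve generates a hypersurface of mean curvature $H$. By Gronwall's inequality it exists for $|\theta|\le\pi$ when $m$ is large. With $\hat\omega=\omega(p)/\omega(p_*)$, it satisfies
\begin{equation}\label{eq:close}
(z,w)=(z_0,w_0)+O(\eps^2),\qquad\kappa=H-\cos\theta+O(\eps^2),\qquad\hat\omega=\frac{H-1}{H-\cos\theta}+O(\eps^2)
\end{equation}
in $C^1([-\pi,\pi])$. Moreover $|A|^2=\kappa^2+O(\eps^2)$.

\medskip
{\it Step 2: Choice of the endpoints.}
For small $\psi$ and $\beta$, let
\[
g(\psi,\beta)=\big(p(\psi+\pihalf+\beta)-p(\psi-\pihalf-\beta)\big)\cdot\nu(\psi).
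\]
By \eqref{eq:close}, the function $g(\cdot,0)$ differs by $O(\eps^2)$ in $C^1$ from
\[
g_0(\psi)=-\int_{-\pi/2}^{\pi/2}\frac{\sin\vt\,d\vt}{H-\cos(\vt+\psi)},\qquad\text{where}\quad g_0(0)=0,\quad g_0'(0)=\int_{-\pi/2}^{\pi/2}\frac{\sin^2\vt\,d\vt}{(H-\cos\vt)^2}>0 .
\]
Hence $g(\cdot,0)$ has a nondegenerate zero $\psi_0=O(\eps^2)$. For fixed $m$, it extends to a continuous family of zeros $\psi_\beta$ of $g(\cdot,\beta)$ for small $\beta\ge0$. Let $M^\beta$ be the hypersurface generated by the arc $|\theta-\psi_\beta|\le\pihalf+\beta$.

\medskip
{\it Step 3: Stability of $M^0$.}
The first Dirichlet eigenfunction of $L$ on the connected hypersurface $M^0$ is simple and positive, hence invariant. It therefore suffices to consider functions of $\vt=\theta-\psi_0\in[-\pihalf,\pihalf]$ that vanish at the endpoints. Dropping a positive constant factor, and using \eqref{eq:close}, we have for such functions
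\begin{equation}\label{eq:q1d}
q(\vp)=\int_{-\pi/2}^{\pi/2}\Big(\kappa\,\vp_\vt^2-\frac{|A|^2}{\kappa}\vp^2\Big)\hat\omega\,d\vt=(H-1)\int_{-\pi/2}^{\pi/2}\big(\vp_\vt^2-\vp^2\big)\,d\vt+O(\eps^2)\|\vp\|_{H^1}^2 .
\end{equation}
Let $e=\nu(\psi_0)$ and $j=\nu\cdot e=\cos\vt$. By \eqref{eq:q1d},
\begin{equation}\label{eq:gap}
q(\xi)\ge c\|\xi\|_{H^1}^2\qquad\text{for all }\xi\in H_0^1(-\pihalf,\pihalf)\text{ with }\int\xi j\,d\vt=0 .
\end{equation}
The error in \eqref{eq:q1d} is too large to determine the sign of $q(j)$, so we use the exact formula \eqref{eq:Lj}. Since $\psi_0=O(\eps^2)$ and $y=\eps^{-1}+w_0(\vt)+O(\eps)$, we have
\[
e_y=\eps+O(\eps^2),\qquad\nu_y=\sin\vt+\eps\cos\vt+O(\eps^2),\qquad y^{-2}=\eps^2\big(1-2\eps w_0(\vt)+O(\eps^2)\big).
\]
The first term on the right of \eqref{eq:Lj} is $O(1/m)=O(\eps^5)$. Consequently
\begin{equation}\label{eq:Ljexp}
Lj=e_y\,\eps^2\Big(\sin\vt-\eps\big(2w_0(\vt)\sin\vt-\cos\vt\big)\Big)+O(\eps^5).
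\end{equation}
For $\vp\in H^1_0$, the bilinear form associated with $q$ is
\[
q(j,\vp)=-\int_{-\pi/2}^{\pi/2}\vp\,Lj\,\frac{\hat\omega}{\kappa}\,d\vt,\qquad\text{where}\quad\frac{\hat\omega}{\kappa}=\frac{H-1}{(H-\cos\vt)^2}+O(\eps^2).
\]
For $\vp=j$, the leading term $e_y\eps^2\sin\vt$ in \eqref{eq:Ljexp} contributes only $O(\eps^5)$, because it is odd. We obtain
\[
q(j)=(H-1)\,J\,\eps^4+O(\eps^5),\qquad |q(j,\xi)|\le C\eps^3\|\xi\|_{H^1}.
\]
Now write $\vp=tj+\xi$ with $\xi$ as in \eqref{eq:gap}. As $J>0$, for small $\eps$ we get
\[
q(\vp)\ge c\eps^4t^2-C\eps^3|t|\,\|\xi\|_{H^1}+c\|\xi\|_{H^1}^2\ge\big(c\eps^4-C'\eps^6\big)t^2+\tfrac c2\|\xi\|_{H^1}^2 .
\]
Thus $q$ is positive definite on $H^1_0(M^0)$ for all large $m$.

\medskip
{\it Step 4: Conclusion.}
Fix such an $m$, and let $M_1=M^\beta$ with $\beta>0$ small depending on $m$. Then (a) holds by continuity. The arc is embedded, since for $\beta=0$ it is a strictly convex arc that turns by $\pi$. By Step 2, its chord is $p_+-p_-=\ell\,T(\psi_\beta)$ for some $\ell>0$, while
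\[
N_\pm=\cos\beta\,\nu(\psi_\beta)\pm\sin\beta\,T(\psi_\beta).
\]
Hence $(p_\mp-p_\pm)\cdot N_\pm=-\ell\sin\beta<0$. As $N_\pm\to e$ for $\beta\to0$ and $e_y=\eps+O(\eps^2)$, this proves (b).

Finally, for $\beta=0$ the function $(p-p_-)\cdot N_-$ has unit derivative in arclength at $p_-$ and is strictly increasing on the first half of the arc. It therefore remains positive on the first half, apart from $p_-$, for small $\beta$. The second half is treated in the same way, which proves (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ext}}
Fix $m$ large and let $M_1$ be as in Proposition~\ref{prop:ring}.

\medskip
{\it Step 1: The second drop.}
Set $R=(m+2)/H$ and $h_0=2/\eps$. We use coordinates $h=Y_1$ and $\rho=(|X|^2+Y_2^2)^{1/2}$. The sphere of radius $R$ centered at the point $(\rho,h)=(0,h_0)$ has mean curvature $H$. For $\gamma\ge0$, let $M_2^\gamma$ be its part in $\{h\ge h_0-R\sin\gamma\}$.

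On $H^1_0$ of the hemisphere $M_2^0$, the form $q$ is nonnegative. Its kernel is spanned by the function $h-h_0$, whose mean is positive. Together with Proposition~\ref{prop:ring}(a), this shows that $q$ is positive definite on the functions of mean zero in $H^1_0(M_1\cup M_2^0)$. The same is then true for $M_2:=M_2^\gamma$ if $\gamma>0$ is small, and we fix such a $\gamma$ with $2m\tan\gamma\le1$. By Lemma~\ref{lem:pin}, there is $\Lambda>0$ such that
\begin{equation}\label{eq:robin}
q(\vp)+\Lambda\int_{\partial M}\vp^2
\end{equation}
is coercive on $H^1(M)$ for $M=M_1$, and on the functions of mean zero in $H^1(M)$ for $M=M_1\cup M_2$.

\medskip
{\it Step 2: An obstacle for $M_1$.}
By Proposition~\ref{prop:ring}(b),
\[
\Pi_1=\big\{(x,y)\in\R^2:\ (|x|,|y|)\cdot N_\pm\le p_\pm\cdot N_\pm\ \text{ for both signs}\big\}
\]
is an octagon, and $p_\pm$ and their reflections in the axes lie in the relative interiors of its eight sides. Consider the compact set $S_2=\{\rho\le R,\ h_0-1\le h\le h_0\}\subset\R^n$. On $S_2$ we have
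\[
(|X|,|Y|)\cdot N_\pm\le R+2\eps(R+h_0)=(1+2\eps)\frac{m+2}{H}+4,\qquad\text{whereas}\qquad p_\pm\cdot N_\pm\ge(1-4\eps^2)(m-C).
\]
As $H>1$, the image of $S_2$ under $(X,Y)\mapsto(|X|,|Y|)$ lies in $\Pi_1^\circ$ for large $m$. Lemma~\ref{lem:body} thus provides a smooth invariant function $G_1$ on $\R^n$ with positive definite Hessian and $G_1<0$ on $S_2$. The boundary of $\Om_1=\{G_1\le0\}$ meets $M_1$ orthogonally along $\partial M_1$, and $\II(\nu,\nu)=\Lambda$ there.

By Proposition~\ref{prop:ring}(c), $M_1\setminus\partial M_1$ lies outside $\Om_1$. Let $W_1\subset\partial\Om_1$ be generated by the arc of the profile curve from $p_-$ to $p_+$, and let $E_1$ be the region between $W_1$ and $M_1$. The arc generating $W_1$ lies in the thin triangle formed by the chord $[p_-,p_+]$ and the tangent lines at $p_\pm$. So for large $m$,
\[
\overline{E_1}\subset S_1:=\big\{\rho\le\tfrac32m,\ |h|\le\tfrac34h_0\big\}.
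\]

\medskip
{\it Step 3: An obstacle for $M_2$.}
In the $(\rho,h)$-plane, consider the pentagon
\[
\Pi_2=\{h+|\rho|\tan\gamma\le h_0,\quad|\rho|\le2m,\quad h\ge-h_0\}.
\]
Its two upper sides lie on lines through the center of the sphere. They therefore meet the profile of $M_2$ orthogonally at its endpoints $(\pm R\cos\gamma,\,h_0-R\sin\gamma)$, and the rest of this profile lies outside $\Pi_2$. The profile of $S_1$ lies in $\Pi_2^\circ$. We apply Lemma~\ref{lem:body}, marking these two endpoints and the midpoints of the other sides. It gives a smooth function $G_2$ on $\R^n$ with positive definite Hessian and $G_2<0$ on $S_1$. The boundary of $\Om_2=\{G_2\le0\}$ meets $M_2$ orthogonally along $\partial M_2$, and $\II(\nu,\nu)=\Lambda$ there.

Let $W_2$ be the upper cap of $\partial\Om_2$ bounded by $\partial M_2$, and let $E_2$ be the region between $W_2$ and $M_2$. Then $W_2\subset S_2$ and $\overline{E_2}\subset\{h\ge h_0-1\}$. In particular $\overline{E_1}\cap\overline{E_2}=\emptyset$.

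\medskip
{\it Step 4: Conclusion.}
Let $\Om=\{\max_\delta(G_1,G_2)\le0\}$. This is a smooth strictly convex body contained in $\Om_1\cap\Om_2$. We have $G_2<0=G_1$ on $W_1$ and $G_1<0=G_2$ on $W_2$. So for small $\delta$, the body $\Om$ coincides with $\Om_i$ near $W_i$ for $i=1,2$. Hence $E_1$ and $E_2$ are critical in $\R^n\setminus\Om$, with interfaces $M_1$ and $M_2$, and the second variation \eqref{eq:Q} is exactly the form \eqref{eq:robin}. By Step 1, $E_1$ is strongly stable and $E_1\cup E_2$ is strictly stable. The estimate \eqref{eq:quad} follows from Lemma~\ref{lem:local}. \qed

\section{Stable patterns outside a convex obstacle}

In this section we prove Theorem~\ref{thm:pattern}. The only input from the previous section is the strong stability of $E_1$. The barriers in Step 2 are of a type that is standard for this equation; see for instance \cite{Chen}.

\begin{proof}[Proof of Theorem~\ref{thm:pattern}]
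Write $U=\R^n\setminus\Om$, and let $\eta=-N$ be the outer conormal of $M_1$.

\medskip
{\it Step 1: Geometric barriers.}
For small $\mu>0$ the form $Q(\vp)-\mu\int_{\partial M_1}\vp^2$ is still positive definite. Its first eigenfunction $\vp$ is smooth and positive up to the boundary, and satisfies
\[
-L\vp>0\ \text{ on }M_1,\qquad\partial_\eta\vp+\II(\nu,\nu)\vp=\mu\vp>0\ \text{ on }\partial M_1 .
\]
Extend $\vp\nu$ to a compactly supported vector field tangent to $\Si$. Let $E^s$ and $M^s$ be the images of $E_1$ and $M_1$ under its flow. At $s=0$, the derivative of the mean curvature $H_s$ of $M^s$ is $-L\vp$. The derivative of $\nu_s\cdot N$ along $\partial M^s$ is $-\nabla\vp\cdot N+\II(\nu,\nu)\vp=\mu\vp$. Thus for a small fixed $s>0$, the sets $E^{-s}\subset E^{s}$ have disjoint interfaces and
\[
\pm(H_{\pm s}-H)>0\ \text{ on }M^{\pm s},\qquad\pm\,\nu_{\pm s}\cdot N>0\ \text{ on }\partial M^{\pm s}.
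\]
Let $d_\pm$ be the signed distance to a smooth extension of $M^{\pm s}$ across $\Si$, negative on the side of $E^{\pm s}$. For small $\delta>0$, the tubes $T_\pm=\{|d_\pm|\le2\delta\}$ around $M^{\pm s}$ in $\overline U$ are disjoint, and
\begin{equation}\label{eq:barrier}
\pm(\Delta d_\pm-H)\ge c>0\ \text{ in }T_\pm,\qquad\pm\partial_Nd_\pm>0\ \text{ on }T_\pm\cap\Si .
\end{equation}
Let $\zeta$ be smooth, odd and nondecreasing, with $\zeta(t)=t$ for $|t|\le\delta$ and $\zeta$ constant for $t\ge2\delta$. Extend $\zeta(d_\pm)$ by constants to a smooth function $D_\pm$ on $\overline U$. Then $D_+\le D_-$.

\medskip
{\it Step 2: Sub- and supersolutions.}
The function $V(t)=(1+e^{-t/\sqrt2})^{-1}$ satisfies $V'=V(1-V)/\sqrt2$. For small $\sigma$, it follows that
\[
V''+f(V)=\sigma HV',\qquad f'(V)\le-\tfrac14+CV'.
\]
Set $u_\pm=V(-D_\pm/\sigma)\pm\sigma^2$, so that $u_-<u_+$. Where $|d_\pm|\le\delta$, the estimate \eqref{eq:barrier} gives
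\[
\pm\big(\sigma^2\Delta u_\pm+f(u_\pm)\big)=\pm\sigma V'(H-\Delta d_\pm)+\sigma^2f'(V)+O(\sigma^4)\le(C\sigma^2-c\sigma)V'-\tfrac14\sigma^2+O(\sigma^4)<0 .
\]
Elsewhere $V'$, $V''$ and $f(V)$ are $O(e^{-c/\sigma})$, so the left-hand side is again negative. Also $\mp\partial_Nu_\pm\ge0$ on $\Si$ by \eqref{eq:barrier}. As $-N$ is the outer normal of $U$, the function $u_+$ is a strict supersolution and $u_-$ is a strict subsolution of the Neumann problem.

\medskip
{\it Step 3: Minimization.}
The function $\underline u=\max(u_-,0)$ is a weak subsolution with bounded, nonempty support. The function $\overline u=\min(u_+,1)$ is a weak supersolution, and $\overline u\le2\sigma^2$ outside a bounded set. Let $\Phi(t)=-\int_0^tf$, so that $\Phi(t)\ge ct^2$ on $[0,2\sigma^2]$. The energy $\int_U\frac{\sigma^2}2|\nabla u|^2+\Phi(u)$ is thus coercive and weakly lower semicontinuous on $\{u\in H^1(U):\underline u\le u\le\overline u\}$, and has a minimizer $u$ there.

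By the usual truncation argument \cite[Theorem I.2.4]{Struwe}, $u$ solves the equation with the Neumann condition. As a bounded solution in $H^1(U)$, it is smooth and tends to $0$ at infinity. The strong maximum principle and Hopf's lemma give $\underline u<u<\overline u$ on $\overline U$. So for each $\vp\in C_c^\infty(\R^n)$, the function $u+t\vp$ is admissible for small $|t|$. The second derivative of the energy at $t=0$ is therefore nonnegative, which is the claimed stability.
\end{proof}

\section{Stable surfaces inside a convex body in $\R^3$}

\subsection{A stable annulus}
A short cylinder between parallel planes is stable, with a kernel given by horizontal translations. We remove this kernel by using a piece of an unduloid that runs from a neck past the next inflection point.

\begin{proof}[Proof of Theorem~\ref{thm:int}{\rm(i)}]
For small $a>0$, let $r(z)$ solve
\[
-\frac{r''}{(1+r'^2)^{3/2}}+\frac1{r\,(1+r'^2)^{1/2}}=1,\qquad r(0)=1-a,\quad r'(0)=0 .
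\]
Then $r=1-a\cos z+O(a^2)$ in $C^2([-1,\pi])$. Set $z_1=\frac{3\pi}4$, so that $r'(z_1)>0>r''(z_1)$. Let $M^b$ be the surface obtained by rotating the graph of $r$ over $[-b,z_1]$ about the $z$-axis. It has $H=1$.

\medskip
{\it Step 1: The form $q$ is positive definite on the functions of mean zero in $H^1(M^0)$.}
We expand in Fourier modes in the angle $\vt$ of rotation. The constraint affects only the zeroth mode. For $a=0$, the form on that mode is $2\pi\int_0^{z_1}(\vp'^2-\vp^2)\,dz$. It is coercive on functions of mean zero because $z_1<\pi$, and this persists for small $a$.

For the first mode let $k=(1+r'^2)^{-1/2}>0$. The function $k\cos\vt$ is a component of $\nu$, so it is a Jacobi field. With $s$ the arclength of the profile, an integration by parts gives
\[
q(k\psi\cos\vt)=\pi\int k^2\psi_s^2\,r\,ds+\pi\Big[r\,k\,k_s\,\psi^2\Big]_{z=0}^{z=z_1}
\]
for every $\psi=\psi(s)$. Now $k_s=-r'r''(1+r'^2)^{-2}$ vanishes at $z=0$ and is positive at $z=z_1$. Hence the right-hand side is positive unless $\psi=0$. The same holds with $\sin\vt$ in place of $\cos\vt$, and $q$ only increases on passing to higher modes.

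\medskip
{\it Step 2: The body.}
For small $b>0$, the form $q$ is still coercive on the functions of mean zero on $M:=M^b$, and $r'(-b)<0$. By the trace inequality, $q(\vp)-\Lambda\int_{\partial M}\vp^2$ is coercive on these functions for some small $\Lambda>0$.

In the $(r,z)$-plane, the outer conormals at the two endpoints of the profile are close to $(0,\pm1)$, and both have positive $r$-component. The lines through the endpoints that are orthogonal to the profile, together with their reflections in the $z$-axis, thus bound a quadrilateral $\Pi$. The endpoints lie in the relative interiors of two of its sides, and the rest of the profile lies in $\Pi^\circ$. Choose a compact set $K_0\subset\Pi^\circ$ such that the convex hull of $K_0$ and the two endpoints contains the rest of the profile in its interior. This is possible because the profile is transversal to the sides.

Lemma~\ref{lem:body} now gives a smooth strictly convex body of revolution in which $M$ is properly embedded. Its boundary meets $M$ orthogonally, with $\II(\nu,\nu)=\Lambda$ along $\partial M$. The side of $M$ containing the axis is therefore strictly stable, and \eqref{eq:JP} shows that it is a strict local minimizer.
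\end{proof}

\subsection{Surfaces with connected boundary}
Step 1 below follows Nunes \cite{Nunes}, whose argument adapts that of Hersch \cite{Hersch}. The new point is to express both it and a lower bound for $H^2|M|$ in terms of the length of the Gauss image of the contact line. The lower bound is in the spirit of \cite{CGR}.

\begin{proof}[Proof of Theorem~\ref{thm:int}{\rm(ii)}]
Let $M$ have genus $g$ and Gauss curvature $K$, and let $\tau$ be the unit tangent of the closed curve $\partial M$. The outer conormal of $M$ is $N$, so the geodesic curvature of $\partial M$ is $\II(\tau,\tau)$. Let $\ell$ be the length of the closed spherical curve $N|_{\partial M}$. Since $\II$ is positive definite, we have $\II(\tau,\nu)^2\le\II(\tau,\tau)\II(\nu,\nu)$, and hence
\begin{equation}\label{eq:ell}
\ell=\int_{\partial M}\sqrt{\II(\tau,\tau)^2+\II(\tau,\nu)^2}<\int_{\partial M}\Big(\II(\tau,\tau)+\tfrac12\II(\nu,\nu)\Big).
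\end{equation}

{\it Step 1: An upper bound.}
The components $\nu_i$ of $\nu$ satisfy $\sum_iQ(\nu_i)=-\int_{\partial M}\II(\nu,\nu)<0$. So $Q(j)<0$ for some $j=\nu_i$, and $\int j\ne0$ by stability. For $\vp\in H^1_0(M)$ we have $Q(\vp,j)=0$ because $Lj=0$. Choosing $t$ so that $\vp-tj$ has mean zero gives $0\le Q(\vp)+t^2Q(j)$. Thus $Q\ge0$ on $H^1_0(M)$.

By Gabard's theorem \cite{Gabard}, a compact Riemann surface of genus $g$ with $r$ boundary curves admits a proper holomorphic map to the disc of degree at most $g+r$. Here $r=1$. Identifying the disc with a hemisphere, we obtain a branched conformal map $(\vp_1,\vp_2,\vp_3):M\to\Sp^2$ with $\vp_3=0$ on $\partial M$ and Dirichlet integral at most $4\pi(g+1)$. By Hersch's argument, we may compose it with an automorphism of the hemisphere so that $\vp_1$ and $\vp_2$ have mean zero. Summing the three inequalities $Q(\vp_i)\ge0$ gives
\[
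\int_M|A|^2+\int_{\partial M}\II(\nu,\nu)\le4\pi(g+1).
\]
Now $|A|^2=H^2-2K$, and $\int_MK=2\pi(1-2g)-\int_{\partial M}\II(\tau,\tau)$ by Gauss--Bonnet. Together with \eqref{eq:ell}, this yields
\begin{equation}\label{eq:upper}
H^2|M|+2\ell<4\pi(2-g).
\end{equation}

{\it Step 2: A lower bound.}
By Crofton's formula, the number of zeros of $e\cdot N$ on $\partial M$ has integral $4\ell$ over $e\in\Sp^2$. For a.e.\ $e$ this number is even. So the set of $e$ for which there is a zero has area at most $2\ell$. As $\partial M$ is connected, the remaining directions form the set $\mathcal U\cup(-\mathcal U)$, where
\[
\mathcal U=\{e\in\Sp^2:e\cdot N<0\text{ on }\partial M\}.
\]
Hence $|\mathcal U|\ge2\pi-\ell$.

For $e\in\mathcal U$, the function $x\cdot e$ has negative outer conormal derivative along $\partial M$, so it attains its maximum at an interior point of $M$. At that point $K\ge0$ and $e=\pm\nu$. If $H\ne0$ the sign is that of $H$, and if $H=0$ then $K=0$ there. In either case the area formula and $K\le H^2/4$ give $|\mathcal U|\le\int_{\{K\ge0\}}K\le\frac14H^2|M|$. Consequently
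\[
H^2|M|+2\ell\ge\tfrac12H^2|M|+2\ell\ge4\pi .
\]
Comparing with \eqref{eq:upper}, we find $g<1$. Thus $M$ is a disc.
\end{proof}

\end{document}
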